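\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}
\newcommand{\df}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}

\title{Escape from compact sets and isometric circles in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Le Donne and Paddeu proved that normal curves in a Carnot group of step $s$ escape at rate at least $t^{1/s}$. We determine the steps for which the same holds for all subRiemannian geodesics, abnormal ones included. It holds if $s\leq 3$. For every $s\geq4$ it fails: some subRiemannian Carnot group of step $s$ contains an isometrically embedded circle. In particular, geodesic loops exist in Carnot groups, and some nilpotent group of class $4$ has a Cayley graph that is not strongly shortcut.
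\end{abstract}

\tableofcontents

\section{Introduction}

Must a geodesic of a subRiemannian Carnot group leave every compact set? By a \emph{geodesic} we mean a curve that is parametrized by arc-length and locally length-minimizing. Le Donne and Paddeu \cite{LP} gave a positive answer for the solutions of the normal equation. They proved that in a subFinsler Carnot group of step $s$, a unit-speed normal curve with $\gamma(0)=1_G$ and co-vector $\lambda$ satisfies
\begin{equation}\label{e LP}
d(\gamma(0),\gamma(t))\geq \epsilon\,|\lambda|^{-1/s}|t|^{1/s}-1,
\end{equation}
where $\epsilon>0$ depends only on the group and on the norm chosen for co-vectors. They also showed that the exponent is optimal.

Their theorem does not cover strictly abnormal geodesics, and so it leaves open two problems raised in \cite{LP}. The first is whether Carnot groups have geodesic loops. The second, motivated by the work of Hoda \cite{Hoda}, is to prove that they contain no \emph{isometric circle}, that is, no isometric copy of a circle with its length distance. An isometric circle is a periodic geodesic that is minimizing on every half period.

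We settle both problems, and we find the exact range of steps in which normality can be dropped from the escape theorem.

\begin{teo}[Geodesics escape exactly up to step $3$]\label{t main}
Let $s\geq1$ be an integer.
\begin{enumerate}
\item[(i)] If $s\leq3$, then for every geodesic $\gamma:I\to G$ in a subRiemannian Carnot group of step $s$, with $0\in I$, there is $\epsilon>0$ such that
\begin{equation}\label{e escape}
d(\gamma(0),\gamma(t))\geq\epsilon\min\big(|t|,|t|^{1/s}\big),\qquad\forall t\in I.
\end{equation}
\item[(ii)] If $s\geq4$, then some subRiemannian Carnot group of step $s$ contains a real-analytic isometric circle. For $s=4$, the group can be chosen with rational structure constants, and so that the same curve is an isometric circle for every norm on the first stratum that is close enough to the Euclidean one.
\end{enumerate}
\end{teo}

Dilating the circle, we see that a subRiemannian manifold can have arbitrarily short periodic geodesics. There is also a consequence for discrete groups. By \cite{Hoda}, a geodesic space is \emph{strongly shortcut} exactly when none of its asymptotic cones contains an isometric circle of length $1$, and a group is strongly shortcut exactly when one of its Cayley graphs is.

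\begin{cor}\label{c groups}
Every finitely generated nilpotent group of class at most $3$ is strongly shortcut. Some finitely generated nilpotent group of class $4$ has a Cayley graph that is not strongly shortcut.
\end{cor}

The main contribution is part (ii). Part (i) combines the method of \cite{LP} with the known analysis of minimizers in step $3$, due to Tan and Yang \cite{TY} and to Le Donne, Leonardi, Monti and Vittone \cite{LLMV}. To our knowledge, the earlier results on loops and circles in Carnot groups are all non-existence results: besides \cite{LP}, see \cite{BD} for jet spaces and \cite[Lemma 1.7]{Creutz} for isometric circles in finite-dimensional normed spaces. Strictly abnormal minimizers were discovered by Montgomery \cite{Mont}, and in Carnot groups by Gol\'e and Karidi \cite{GK}. The discrete Heisenberg groups were known to be strongly shortcut by work of Hoda and Przytycki, see \cite[Section 1]{Hoda}. Non-nilpotent groups with isometric circles in simply connected asymptotic cones appear in \cite{CHW,HR}.

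The rank of the group in part (ii) is large, and we do not estimate it. We also do not decide whether some nilpotent group fails to be strongly shortcut for all generating sets.

\subsection{The basic case of a parabola}
The mechanism that produces loops is visible in the curve $c(t)=(e^{it},e^{2it})\in\C^2$. If $p(t)=\cos(t-a)$, then $p$ and $p^2$ are affine functions of $c(t)$. So $c$ has a family of planar projections, each of which runs back and forth along the parabola $y=x^2$. Such a projection lifts to a loop in every Carnot group of rank $2$.

On the other hand, the free group of rank $2$ and step $4$ records the integral of $(y-x^2)^2\df x$. If this integral vanishes on a curve along which $x$ increases, then the curve lies on the parabola. Each projection is useless at its two turning points, but these points move with $a$. Hence, in a group that records all the projections, $c$ lifts to a loop whose short arcs are rigid. Proposition~\ref{p rank4} makes this precise.

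\subsection{The strategy of the proof}
To make half of the loop minimizing, we use many frequencies: $c(t)=(\rho_je^{ijt})_{j=1}^N$. We choose the radii so that $c$ is optimal in Brockett's isoperimetric problem \cite{Brockett}, and we quotient the free step-$2$ group by the line spanned by the area of $c$. The curve then closes up. Half of $c$ is almost orthogonal to a subspace of dimension proportional to $N$, which is an instance of Slepian's concentration phenomenon \cite{Slepian}. We deduce that every shorter competitor stays within $O(N^{-m})$ of one of the two halves, for every $m$.

We then add the parabolic constraints, which do not open the loop. They exclude shorter competitors in a tube of radius $N^{-k}$ around each half, for a fixed $k$. For large $N$ no competitor is left. Rigidity through the integral of a square goes back to Montgomery \cite{Mont} and to Liu and Sussmann \cite{LS}. We use an approximate calibration that depends on the competitor, a device that also appears in \cite{CLN}.

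\subsection{Organization of the paper}
Section~\ref{s prel} fixes the notation, lists the results that we quote, and proves a stable form of Brockett's inequality. Section~\ref{s main} contains the proofs of Theorem~\ref{t main} and Corollary~\ref{c groups}. In Section~\ref{s ex} we give periodic geodesics in rank $4$ and step $4$, and in all free Carnot groups of step at least $7$. There we also show that Theorem~\ref{t main}(i) fails in step $2$ for a smooth strongly convex norm.

\section{Preliminaries}\label{s prel}

\subsection{Carnot groups and lifts}
A \emph{Carnot group} of step $s$ is a simply connected Lie group $G$ with Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_s$, where $[V_1,V_j]=V_{j+1}$, $V_s\neq0$ and $V_{s+1}=0$. Its \emph{rank} is $\dim V_1$. An absolutely continuous curve $\gamma$ is \emph{horizontal} if its \emph{control} $u:=\df L_\gamma^{-1}\dot\gamma$ takes values in $V_1$. A norm $\|\cdot\|$ on $V_1$ gives the length $\int\|u\|$ and the Carnot--Carath\'eodory distance $d$. The group is \emph{subRiemannian} if the norm is Euclidean. The dilation $\delta_\tau$ is the automorphism that acts on $V_j$ as multiplication by $\tau^j$. We denote by $F_{r,s}$ the free Carnot group of rank $r$ and step $s$.

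\begin{defi}
The \emph{lift} of a Lipschitz curve $f$ in $V_1$ is the horizontal curve from $1_G$ with control $\dot f$. Its length is $L(f):=\int\|\dot f\|$. A loop $f$ \emph{closes in $G$} if its lift is a loop.
\end{defi}

We write $*$ for concatenation. We use the following consequence of Palais's integrability theorem \cite{Palais}. Let $X,Y$ be complete vector fields on a manifold $M$ whose brackets of length $s+1$ vanish. Then $F_{2,s}$ acts on $M$, and each orbit map $F_{2,s}\to M$ sends the two left-invariant generators to $X$ and $Y$. Applying this to $X=\partial_x+(y-x^2)^2\partial_w$ and $Y=\partial_y$ on $\R^3$, we get
\begin{equation}\label{e parabola}
\text{the loop $(x,y)$ closes in }F_{2,4}\quad\Longrightarrow\quad\oint(y-x^2)^2\,\df x=0 .
\end{equation}

\subsection{Normal and abnormal curves}
Set $E:=\frac12\|\cdot\|^2$. A horizontal curve is \emph{normal} if there is $\lambda\in\mathfrak g^*$ such that $\lambda\circ\Ad_{\gamma(t)}|_{V_1}$ is a sub-differential of $E$ at $u(t)$ for almost every $t$. In that case $\lambda(\Ad_\gamma u)=\|u\|^2$. Normal curves of subRiemannian Carnot groups are real-analytic, since they are projections of the trajectories of an analytic Hamiltonian. We quote four more facts.

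\begin{enumerate}
\item[(F1)] \emph{Dilation identity} \cite[Section 3]{LP}. Set $D(g):=\df R_g^{-1}\frac{\df}{\df\tau}\delta_\tau(g)|_{\tau=1}\in\mathfrak g$. If $\gamma$ is horizontal and $\gamma(0)=1_G$, then $\int_0^t\Ad_\gamma u=D(\gamma(t))$. Moreover, $|D(g)|\leq C\max(d(1_G,g),d(1_G,g)^s)$ for a constant $C$ independent of $g$.
\item[(F2)] \emph{Goh condition} \cite{AS}, \cite[Chapter 12]{ABB}. If a unit-speed minimizer in a subRiemannian Carnot group is not normal, then some $\lambda\in\mathfrak g^*\setminus\{0\}$ annihilates $\Ad_{\gamma(t)}(V_1\oplus V_2)$ for all $t$.
\item[(F3)] \emph{Regular abnormal curves} \cite{LS}. Consider a smooth horizontal curve with nonvanishing velocity in a subRiemannian Carnot group of rank $2$. Suppose it carries a co-vector that is transported by the flow of its control, always annihilates the left-invariant extension of $V_1\oplus V_2$, and never annihilates that of $V_3$. Then the curve is locally minimizing.
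\item[(F4)] If $E$ is smooth with positive definite Hessian away from $0$, then unit-speed normal curves are locally minimizing. This is the classical calibration by a field of extremals, see \cite[Section 17.1]{ASa}.
\end{enumerate}

\subsection{Area and energy of loops}
For a Lipschitz loop $f:[0,2\pi]\to\R^{2m}$ set
\[
\En(f):=\frac1{2\pi}\int_0^{2\pi}|\dot f|^2\,\df t,\qquad
A(f):=\frac1{2\pi}\int_0^{2\pi}(\dot ff^T-f\dot f^T)\,\df t .
\]
The skew-symmetric operator $A(f)$ is a line integral, so it does not depend on the parametrization. Integration by parts gives
\begin{equation}\label{e polar}
A(f+w)=A(f)+A(w)+\frac1\pi\int_0^{2\pi}(\dot fw^T-w\dot f^T)\,\df t .
\end{equation}
We write the eigenvalues of a skew-symmetric operator $A$ as $\pm i\mu_j(A)$, with $\mu_1\geq\dots\geq\mu_m\geq0$. By Weyl's inequality, each $\mu_j$ is $1$-Lipschitz for the operator norm. When we view $\C^m$ as a real Euclidean space, we denote multiplication by $i$ by $J$.

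The first claim of the next lemma is Brockett's inequality \cite{Brockett}, see also \cite[Proposition 15]{RS}. We prove it together with the stability estimate that we need.

\begin{lemma}\label{l Brockett}
Let $f:[0,2\pi]\to\R^{2m}$ be a Lipschitz loop and let $\mu_j:=\mu_j(A(f))$. Then
\[
\Delta:=\En(f)-\sum_{j=1}^mj\mu_j\geq0 .
\]
Suppose moreover that $\R^{2m}=\C^m$ and $A(f)=J\diag(\mu_j)$, with $\mu_m>0$ and $\mu_j-\mu_{j+1}\geq\varkappa>0$ for $j<m$. Then there are $\alpha_j,\alpha_j'\in\C$ such that
\[
\big|f(t)-(\alpha_j+\alpha'_je^{ijt})_{j=1}^m\big|\leq5m\sqrt\Delta\,\big(1+\sqrt{\En(f)/\varkappa}\big),\qquad\forall t .
\]
\end{lemma}

\begin{proof}
For the first claim, read the argument with $\varkappa=0$. Expand
\[
f(t)=f_0+\sum_{k\geq1}\sqrt{2/k}\,\Rea(g_ke^{ikt}),\qquad g_k\in\R^{2m}\otimes\C .
\]
Then
\[
\En(f)=\sum_{k\geq1}k|g_k|^2,\qquad H:=-iA(f)=\sum_{k\geq1}(g_kg_k^*-\bar g_k\bar g_k^*).
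\]
Let $e_1,\dots,e_m$ be orthonormal eigenvectors of $H$ with eigenvalues $\mu_1,\dots,\mu_m$. For $0\leq l<m$, let $Q_l$ be the orthogonal projection onto the span of $e_{l+1},\dots,e_m$. Let $\Pi_l$ be the orthogonal projection onto an $(m-l)$-dimensional subspace of the span of $e_1,\dots,e_m$ that is orthogonal to $g_1,\dots,g_l$. For $l\geq m$ set $Q_l=\Pi_l=0$. On the one hand,
\[
\tr(\Pi_lH)\leq\sum_{k>l}|\Pi_lg_k|^2=\sum_{k>l}|g_k|^2-\sum_{k>l}|g_k-\Pi_lg_k|^2 .
\]
On the other hand, the numbers $p_j:=|\Pi_le_j|^2\in[0,1]$ satisfy
$\sum_{j\leq l}p_j=\sum_{j>l}(1-p_j)=\frac12\|\Pi_l-Q_l\|_{HS}^2$. Hence
\[
\tr(\Pi_lH)=\sum_j\mu_jp_j\geq\sum_{j>l}\mu_j+\frac\varkappa2\|\Pi_l-Q_l\|_{HS}^2 .
\]
Comparing the two bounds and summing over $l\geq0$, we get
\begin{equation}\label{e deficit}
\Delta\geq\sum_{l\geq0}\sum_{k>l}|g_k-\Pi_lg_k|^2+\frac\varkappa2\sum_{l\geq0}\|\Pi_l-Q_l\|_{HS}^2\geq0 .
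\end{equation}

We turn to the second claim. For $k\leq m$ let $g_k':=(Q_{k-1}-Q_k)g_k\in\C e_k$. Since $\Pi_kg_k=0$, we have
\[
g_k-g_k'=(g_k-\Pi_{k-1}g_k)+(\Pi_{k-1}-Q_{k-1})g_k+(Q_k-\Pi_k)g_k .
\]
So \eqref{e deficit} gives $|g_k-g_k'|\leq\sqrt\Delta\,(1+2\sqrt{2\En(f)/\varkappa})$. The terms with $l\geq m$ in \eqref{e deficit} give $\sum_{k>m}(k-m)|g_k|^2\leq\Delta$, and then $\sum_{k>m}k^{-1/2}|g_k|\leq\sqrt\Delta$ by Cauchy--Schwarz. Therefore $f$ is within the stated distance of
\[
f_0+\sum_{k\leq m}\sqrt{2/k}\,\Rea(g_k'e^{ikt}).
\]
This curve has the required form, because $e_k$ lies in the complexification of the $k$-th coordinate plane and $Je_k=ie_k$.
\end{proof}

\section{Proof of main results}\label{s main}

\subsection{Escape in step at most three}

\begin{proof}[Proof of Theorem~\ref{t main}(i)]
Assume $\gamma(0)=1_G$. Let $I'\subset I$ be a nondegenerate compact interval on which $\gamma$ is minimizing. Let $U_1$ be the smallest subspace that contains $u(t)$ for almost every $t\in I'$. It generates a Carnot subgroup $G'$ with Lie algebra $U_1\oplus U_2\oplus U_3$, where the last strata may be trivial. The left translate $\gamma'$ of $\gamma|_{I'}$ that starts from $1_G$ lies in $G'$ and is minimizing there.

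As in \cite{TY,LLMV}, we check that $\gamma'$ is normal in $G'$. If it is not, take $\lambda\neq0$ from (F2). At the initial time we see that $\lambda$ annihilates $U_1\oplus U_2$. For $Y\in U_2$ we have $\frac{\df}{\df t}\Ad_{\gamma'(t)}Y=[u(t),Y]$, so $\lambda$ also annihilates $[U_1,U_2]=U_3$. This is a contradiction.

It follows that $\gamma$ is analytic on $I$. Choosing $I'\ni0$, and extending the normal co-vector linearly to $\mathfrak g$, we find $\lambda\in\mathfrak g^*$ with $\lambda(\Ad_\gamma u)=1$ on $I'$. By analyticity this identity holds on all of $I$. Now (F1) gives
\[
|t|=|\lambda(D(\gamma(t)))|\leq C|\lambda|\max\big(d(1_G,\gamma(t)),d(1_G,\gamma(t))^s\big),\qquad\forall t\in I,
\]
which implies \eqref{e escape}.
\end{proof}

\subsection{The group and the curve}\label{s group}
Let $N=2n\geq2$ be even. In the rest of this section, $a\lesssim b$ means that $a\leq N^Cb$ for an absolute constant $C$. Since $N\geq2$, this notation also absorbs constant factors.

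Let $V:=\C^N$, viewed as a real Euclidean space with norm $|\cdot|$. Define
\[
\sigma_j:=1+\frac{N-j}{N^2},\qquad\rho_j:=\sqrt{\sigma_j/j},\qquad c(t):=(\rho_je^{ijt})_{j=1}^N .
\]
Set $S:=\diag(\sigma_j)$. A direct computation gives
\[
Z:=A(c)=JS,\qquad v^2:=|c'|^2=\En(c)=\sum_{j=1}^Nj\sigma_j .
\]
We have $\|Z-J\|\leq1/N$, and the first three derivatives of $c$ have size $\lesssim1$.

Consider the functions $\zeta_0:=1$, $\zeta_j:=z_j/\rho_j$ and $\zeta_{-j}:=\bar\zeta_j$ on $V$. To a trigonometric polynomial $p=\sum_{|j|\leq N}\hat p_je^{ijt}$ we associate the affine function $\ell_p:=\sum\hat p_j\zeta_j$, so that $\ell_p(c(t))=p(t)$. Let $\mathcal T$ be the space of real trigonometric polynomials of degree at most $n$. For $p\in\mathcal T$ set
\[
P_p:=\ell_{p^2}-\ell_p^2 .
\]
This real quadratic function vanishes on $c$.

Let $G_0$ be the Carnot group with Lie algebra $\mathfrak g_0:=V\oplus(\mathfrak{so}(V)/\R Z)$, where $[x,y]:=yx^T-xy^T$ for $x,y\in V$. A loop $f$ closes in $G_0$ if and only if $A(f)\in\R Z$.

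Let $\mathfrak f$ be the free nilpotent Lie algebra of step $4$ over $V$. The identity of $V$ extends to a graded homomorphism $\phi:\mathfrak f\to\mathfrak g_0$. Each linear map $(\df\ell_p,\df\ell_{p^2}):V\to\R^2$ extends to a graded homomorphism $\phi_p$ from $\mathfrak f$ to the Lie algebra of $F_{2,4}$.

\begin{defi}
We denote by $G_N$ the Carnot group with Lie algebra $\mathfrak f/\mathfrak i$, where
$\mathfrak i:=\ker\phi\cap\bigcap_{p\in\mathcal T}\ker\phi_p$.
\end{defi}

\begin{lemma}\label{l group}
The group $G_N$ has first stratum $V$, step $4$, and rational structure constants in a suitable basis. The loop $c$ closes in $G_N$. Every loop $f$ that closes in $G_N$ satisfies
\begin{equation}\label{e constraints}
A(f)\in\R Z\qquad\text{and}\qquad\oint_fP_p^2\,\df\ell_p=0,\quad\forall p\in\mathcal T .
\end{equation}
\end{lemma}

\begin{proof}
The map $\phi$ is injective on $V$, and $\phi_{\cos}$ is surjective. So the first stratum is $V$ and the step is $4$.

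Use the coordinates $\Rea\zeta_j,\Ima\zeta_j$ on $V$. As a bivector, $Z$ is a multiple of $\sum_jj\,\partial_{\Rea\zeta_j}\wedge\partial_{\Ima\zeta_j}$. Since $\phi_p$ depends polynomially on $p$, the ideal $\mathfrak i$ does not change if we only use those $p$ with rational coefficients. Hence $\mathfrak i$ is a rational ideal.

A loop $f$ closes in $G_N$ exactly when it closes in $G_0$ and every loop $(\ell_p,\ell_{p^2})\circ f$ closes in $F_{2,4}$. So \eqref{e constraints} follows from \eqref{e parabola}.

Finally, $c$ closes in $G_0$, and $(\ell_p,\ell_{p^2})\circ c=(p,p^2)$. If $\Gamma$ is the lift of $x\mapsto(x,x^2)$ to $F_{2,4}$, then the lift of $(p,p^2)$ is $t\mapsto\Gamma(p(0))^{-1}\Gamma(p(t))$, which is $2\pi$-periodic.
\end{proof}

We shall use two symmetries: the \emph{rotations} $(z_j)\mapsto(e^{ija}z_j)$ and the \emph{conjugation} $z\mapsto\bar z$. They are Euclidean isometries, and they send $c(t)$ to $c(t+a)$ and to $c(-t)$, respectively. They send $Z$ to $\pm Z$, and they permute the pairs $(\ell_p,\ell_{p^2})$. In particular, they preserve each of the two conditions in \eqref{e constraints}.

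\subsection{Short competitors stay near a half of the curve}
Here we use only the first condition in \eqref{e constraints}. We assume that $N\geq50$ is a multiple of $10$, and we set $K:=2N/5$.

\begin{lemma}\label{l dark}
There is a complex subspace $W\subset V$ of complex dimension $K$ whose orthogonal projection $\Pi$ satisfies
\[
\nu_N:=\max_{t\in[0,\pi]}|\Pi c'(t)|=O(N^{-m})\quad\text{as }N\to\infty,\text{ for every }m .
\]
\end{lemma}

\begin{proof}
Fix a smooth real function $\chi$ with compact support in $(0,1)$ that equals $1$ on $[\frac1{20},\frac{19}{20}]$. Let $M:=9N/10$ and $t_l:=\frac{3\pi}2+\frac{\pi(2l-K)}M$ for $1\leq l\leq K$. For $a\in\C^K$ define $\xi(a)\in V$ by
\[
\xi(a)_j:=\frac{\chi(j/N)}{j\rho_j}\sum_{l=1}^Ka_le^{ijt_l}.
\]
We have $\chi(j/N)=1$ for $M$ consecutive integers $j$, and $(j\rho_j)^2\leq2N$. The discrete Parseval identity then gives $|\xi(a)|^2\geq\frac M{2N}|a|^2\geq\frac14|a|^2$. So $W:=\xi(\C^K)$ has dimension $K$. The Hermitian product of $c'(t)$ with $\xi(a)$ is
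\[
i\sum_{l=1}^K\bar a_l\sum_{j\in\Z}\chi(j/N)e^{ij(t-t_l)} .
\]
For $t\in[0,\pi]$, the number $t-t_l$ has distance at least $\pi/18$ from $2\pi\Z$. Summing by parts $m$ times, we see that the inner sum is $O(N^{1-m})$, uniformly in $t$ and $l$. Since $m$ is arbitrary, the lemma follows.
\end{proof}

\begin{prop}\label{p local}
Let $0\leq\delta\leq1$. Let $\eta$ be a Lipschitz curve from $c(0)$ to $c(\pi)$ with Euclidean length at most $(1+\delta)\pi v$, and suppose that $A(\eta*c|_{[\pi,2\pi]})\in\R Z$. Then $\eta$ stays within distance $\lesssim\sqrt{\delta+\nu_N}$ of one of the two arcs $c([0,\pi])$ and $c([\pi,2\pi])$.
\end{prop}

\begin{proof}
Parametrize $\eta$ on $[0,\pi]$ with constant speed, and set $f:=\eta*c|_{[\pi,2\pi]}$. For some $\theta\in\R$ we have
\begin{equation}\label{e f}
\En(f)\leq(1+2\delta)v^2,\qquad A(f)=(1-\theta)Z .
\end{equation}

\emph{Step 1: we may assume $\theta\leq\frac12$.} The curve $\bar c|_{[\pi,2\pi]}$ is $c|_{[0,\pi]}$ travelled backwards. Hence $A(\eta*\bar c|_{[\pi,2\pi]})=A(f)-A(c)=-\theta Z$. Conjugating, we get $A(\bar\eta*c|_{[\pi,2\pi]})=\theta Z$. So replacing $\eta$ with $\bar\eta$ replaces $\theta$ with $1-\theta$ and exchanges the two arcs.

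\emph{Step 2: $|\theta|\lesssim\delta+\nu_N$.} If $\theta<0$, then Lemma~\ref{l Brockett} and \eqref{e f} give $|\theta|\leq2\delta$. Let $0\leq\theta\leq\frac12$. The loop $w:=f-c$ vanishes on $[\pi,2\pi]$, and $|w|,|\dot w|\lesssim1$. We move its $W$-component into new coordinates. Namely, we consider the two linear isometric embeddings
\[
\iota,R:V\to V\oplus W,\qquad\iota z:=(z,0),\qquad Rz:=(z-\Pi z,\Pi z),
\]
and the loop $\tilde f:=\iota c+Rw$.

On $[\pi,2\pi]$ we have $\tilde f=\iota f$. On $[0,\pi]$ we have $\tilde f=Rf+(\iota-R)c$, with $|(\iota-R)c'|\leq\sqrt2\,\nu_N$. Hence
\begin{equation}\label{e upper}
\En(\tilde f)-v^2\lesssim\delta+\nu_N .
\end{equation}
Apply \eqref{e polar} to $\iota c+Rw$ and to $Rc+Rw$, and subtract. Since $w$ is supported in $[0,\pi]$, we obtain
\[
\big\|A(\tilde f)-\iota Z\iota^T+\theta RZR^T\big\|\lesssim\nu_N .
\]
Now $\|RZR^T-RJR^T\|\leq1/N$ and $RJR^T=J(1-\Pi)\oplus J$. Therefore
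\begin{equation}\label{e A0}
\|A(\tilde f)-A_0\|\leq\frac\theta N+N^C\nu_N,\qquad A_0:=J\big(S-\theta(1-\Pi)\big)\oplus(-\theta J).
\end{equation}

By Weyl's inequalities, the eigenvalues of the Hermitian operator $S-\theta(1-\Pi)$, in decreasing order, are $\sigma_j-\theta a_j$ with $0\leq a_j\leq1$. Taking the trace, we can assume $\sum_ja_j=N-K$. These eigenvalues are at least $\frac12\geq\theta$. So they are the first $N$ of the numbers $\mu_j(A_0)$, and the last $K$ of those numbers equal $\theta$. Consequently,
\[
\sum_{j=1}^{N+K}j\mu_j(A_0)\geq v^2-\theta\sum_{j=K+1}^Nj+\theta\sum_{j=N+1}^{N+K}j
=v^2+\theta\Big(\frac{3N^2}{50}-\frac N{10}\Big).
\]
Since $\sum_{j\leq N+K}j\leq2N^2$, Lemma~\ref{l Brockett} and \eqref{e A0} give
\[
\En(\tilde f)\geq v^2+\theta\Big(\frac{3N^2}{50}-\frac N{10}-2N\Big)-2N^{C+2}\nu_N\geq v^2+\theta-2N^{C+2}\nu_N,
\]
where we used $N\geq50$. Together with \eqref{e upper}, this proves Step 2.

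\emph{Step 3: conclusion.} The numbers $\mu_j(A(f))=(1-\theta)\sigma_j$ have gaps at least $1/(2N^2)$. By Step 2, we have $\En(f)-(1-\theta)v^2\lesssim\delta+\nu_N$. So Lemma~\ref{l Brockett} provides $\alpha_j,\alpha_j'\in\C$ with
\[
|f_j(t)-\alpha_j-\alpha_j'e^{ijt}|\lesssim\sqrt{\delta+\nu_N},\qquad\forall t,\ \forall j .
\]
At the times $2\pi$ and $2\pi-\pi/j$ we have $f=c$, which yields $|\alpha_j\pm(\alpha_j'-\rho_j)|\lesssim\sqrt{\delta+\nu_N}$. Hence $|f-c|\lesssim\sqrt{\delta+\nu_N}$ everywhere.
\end{proof}

\subsection{Rigidity near a half of the curve}
We now use the second condition in \eqref{e constraints}, and we allow every even $N\geq2$. If $N\geq4$, set $b:=\pi$ and $p_*(t):=\frac14\sin2t-\cos t$, so that $p_*'=\frac12+\sin t-\sin^2t$. If $N=2$, set $b:=\pi/3$ and $p_*(t):=\sin t$. In both cases $p_*\in\mathcal T$ and $p_*'\geq\frac12$ on $[0,b]$.

\begin{prop}\label{p rigid}
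There is an absolute constant $k$ such that the following holds for every even $N$, with $\epsilon:=N^{-k}$. Let $\|\cdot\|$ be a norm on $V$ with $|\cdot|\leq\|\cdot\|\leq(1+\epsilon)|\cdot|$, and let $0<\tau\leq b+\epsilon$. Let $\eta$ be a Lipschitz curve from $c(0)$ to $c(\tau)$ that stays within distance $\epsilon$ of $c([0,b])$ and satisfies
\[
\int_\eta P_p^2\,\df\ell_p=0,\qquad\forall p\in\mathcal T.
\]
Then $L(\eta)\geq L(c|_{[0,\tau]})$.
\end{prop}

\begin{proof}
The exponents hidden in $\lesssim$ will not depend on $k$. So, by taking $k$ large, we can make any quantity that is $\lesssim\epsilon^{1/4}$ smaller than a prescribed negative power of $N$.

Suppose that $L(\eta)<L(c|_{[0,\tau]})$. Parametrize $\eta$ by Euclidean arc-length on $[0,\Lambda]$, so that $\Lambda\lesssim1$. Since $\rho_1\geq1$, the first coordinate of $\eta$ has a Lipschitz argument $\psi:[0,\Lambda]\to[-2\epsilon,b+2\epsilon]$, with $|\dot\psi|\leq2$, $\psi(0)=0$ and $\psi(\Lambda)=\tau$. Set
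\[
y:=\eta-c\circ\psi,\qquad h:=\max|y| .
\]
Then $y(0)=y(\Lambda)=0$, $|\dot y|\lesssim1$ and $h\lesssim\epsilon$. Moreover $h>0$, since otherwise $\eta$ would cover the arc $c([0,\tau])$.

\emph{Step 1: finitely many quadrics control $y$.} Let $\mathcal B$ consist of $0$ and of the functions $\cos jt$, $\sin jt$ with $1\leq j\leq n$. Set
\[
\mathcal F:=\Big\{p_*+\frac{q+q'}{8N}:q,q'\in\mathcal B\Big\}\subset\mathcal T .
\]
Then $\#\mathcal F\lesssim1$, and $p'\geq\frac38$ on $[0,b]$ for all $p\in\mathcal F$. We claim that at every time
\begin{equation}\label{e quadrics}
|y|\lesssim\max_{p\in\mathcal F}|P_p(\eta)|\lesssim|y| .
\end{equation}
The second inequality holds because $P_p\circ c=0$. For the first, note that $P_p$ is a quadratic form in $p$. Its polarization is given by a second difference:
\[
\ell_{qq'}-\ell_q\ell_{q'}=32N^2\Big(P_{p_*+\frac{q+q'}{8N}}-P_{p_*+\frac q{8N}}-P_{p_*+\frac{q'}{8N}}+P_{p_*}\Big).
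\]
By bilinearity, at the point $\eta(t)$ we get
\[
r:=\max_{|j|,|l|\leq n}|\zeta_{j+l}-\zeta_j\zeta_l|\lesssim\max_{p\in\mathcal F}|P_p| .
\]
Set $e_j:=|\zeta_j-e^{ij\psi}|$. Then $e_1=\big||\zeta_1|-1\big|\leq|\zeta_1\zeta_{-1}-1|\leq r$. Since $|\zeta_j|\leq2$, we also have $e_{j+l}\leq r+e_j+2e_l$ for $1\leq j,l\leq n$. Taking $l=1$ gives $e_j\leq3jr$ for $j\leq n$, and then $e_j\leq10nr$ for all $j\leq N$. This proves \eqref{e quadrics}.

\emph{Step 2: the constraints force $\eta$ to turn.} Let $T:=c'/v$. For $p\in\mathcal F$ we have $\df\ell_p(T(\psi))=p'(\psi)/v\geq1/(4v)$. Fix a negative power $\kappa$ of $N$, with absolute exponent, such that $\kappa|\df\ell_p|\leq1/(8v)$ for all $p\in\mathcal F$. Let $\beta$ be the measure of the set
\[
B:=\{t\in[0,\Lambda]:|\dot\eta(t)-T(\psi(t))|>\kappa\}.
\]
Outside $B$ we have $\df\ell_p(\dot\eta)\geq1/(8v)$. So the constraint $\int_\eta P_p^2\,\df\ell_p=0$ gives
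\[
\int_{[0,\Lambda]\setminus B}P_p(\eta)^2\lesssim\int_BP_p(\eta)^2\lesssim\beta h^2 .
\]
Summing over $\mathcal F$ and using \eqref{e quadrics}, we get $\int_0^\Lambda|y|^2\lesssim\beta h^2$. Since $y(0)=0$ and $|\dot y|\lesssim1$, we also have $h^3\lesssim\int_0^\Lambda|y|^2$. Thus $0<h\lesssim\beta$. By Cauchy--Schwarz, $\int_0^\Lambda|y|\lesssim h\sqrt\beta$, and therefore
\begin{equation}\label{e L1}
\int_0^\Lambda|y|\lesssim\beta^{3/2}\qquad\text{and}\qquad\int_0^\Lambda|y|\lesssim\sqrt\epsilon\,\beta .
\end{equation}

\emph{Step 3: an approximate calibration.} Let $\lambda(t)\in V$ be the subgradient of $\|\cdot\|$ at $c'(t)$ of least Euclidean norm. It is measurable and $2\pi$-periodic, and it satisfies $\langle\lambda,\cdot\rangle\leq\|\cdot\|$ and $\langle\lambda,c'\rangle=\|c'\|$. Hence $|\lambda|\leq1+\epsilon$ and $\langle\lambda,T\rangle\geq1$, so that $|\lambda-T|^2\leq3\epsilon$.

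Set $\delta:=\epsilon^{1/4}\sqrt\beta$, and write $g_\delta(t)$ for the average of a function $g$ over $[t-\delta,t+\delta]$. We still have $\langle\lambda_\delta,\cdot\rangle\leq\|\cdot\|$. Writing $\lambda_\delta=T_\delta+(\lambda-T)_\delta$, we get
\begin{equation}\label{e moll}
|\lambda_\delta-T|\lesssim\sqrt\epsilon+\delta\lesssim\epsilon^{1/4},\qquad\operatorname{Lip}(\lambda_\delta)\lesssim1+\sqrt\epsilon/\delta .
\end{equation}
The function $\|c'\|-\langle\lambda_\delta,c'\rangle$ is nonnegative, and averaging is self-adjoint on the circle. So
\begin{equation}\label{e error}
\int_0^\tau\big(\|c'\|-\langle\lambda_\delta,c'\rangle\big)\leq\int_0^{2\pi}\langle\lambda-\lambda_\delta,c'\rangle=\int_0^{2\pi}\langle\lambda,c'-(c')_\delta\rangle\lesssim\delta^2 .
\end{equation}
Consider the excess $X:=\int_0^\Lambda\big(\|\dot\eta\|-\langle\lambda_\delta\circ\psi,\dot\eta\rangle\big)$. Substituting $\eta=c\circ\psi+y$ and integrating by parts, we find
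\[
X=L(\eta)-\int_0^\tau\langle\lambda_\delta,c'\rangle+\int_0^\Lambda\Big\langle\frac{\df}{\df t}(\lambda_\delta\circ\psi),y\Big\rangle .
\]
The assumption $L(\eta)<L(c|_{[0,\tau]})$, together with \eqref{e L1}, \eqref{e moll} and \eqref{e error}, gives
\[
X\lesssim\delta^2+\Big(1+\frac{\sqrt\epsilon}\delta\Big)\int_0^\Lambda|y|\lesssim\epsilon^{1/4}\beta .
\]
On the other hand, the integrand of $X$ is nonnegative. On $B$, for large $k$, it is at least
\[
1-\langle T\circ\psi,\dot\eta\rangle-\max|\lambda_\delta-T|\geq\frac{\kappa^2}2-\max|\lambda_\delta-T|\geq\frac{\kappa^2}4 .
\]
Hence $\kappa^2\beta\lesssim\epsilon^{1/4}\beta$. Since $\beta>0$, this is impossible for large $k$.
\end{proof}

\subsection{Proof of Theorem~\ref{t main}(ii)}
Let $k$ be as in Proposition~\ref{p rigid}. Let $C$ be the exponent hidden in the conclusion of Proposition~\ref{p local}. By Lemma~\ref{l dark}, we can fix a multiple $N\geq50$ of $10$ with $N^C\sqrt{\nu_N}<\epsilon:=N^{-k}$. Then we fix $\epsilon'>0$ such that
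\[
N^C\sqrt{2\epsilon'+\nu_N}\leq\epsilon\qquad\text{and}\qquad\pi\epsilon'\leq\epsilon .
\]
Equip $G_N$ with any norm satisfying
\begin{equation}\label{e norm}
|\cdot|\leq\|\cdot\|\leq(1+\epsilon')|\cdot| .
\end{equation}
Up to a constant factor, this includes every norm close enough to $|\cdot|$.

By Lemma~\ref{l group}, the lift $\gamma$ of $c$ is analytic and $2\pi$-periodic. Let $2L_0$ be the length of one period. Suppose that the times $a$ and $a+\tau$ split a period into two arcs of length $L_0$. It suffices to show that $d(\gamma(a),\gamma(a+\tau))=L_0$. Indeed, every arc of length at most $L_0$ is then minimizing, so $\gamma$ is an isometric circle.

Suppose that a horizontal curve of length less than $L_0$ joins these two points. Let $\eta$ be its projection to $V$, parametrized as a Lipschitz curve from $c(a)$ to $c(a+\tau)$. The loop $\eta*c|_{[a+\tau,a+2\pi]}$ closes in $G_N$, so it satisfies \eqref{e constraints}. From now on we use only \eqref{e constraints} and \eqref{e norm}. After rotating both the curve and the norm, we can therefore assume $a=0$. Since $P_p$ vanishes on $c$, we have $\int_\eta P_p^2\,\df\ell_p=0$ for all $p\in\mathcal T$.

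Both $\tau v$ and $(2\pi-\tau)v$ are at most $L_0\leq(1+\epsilon')\pi v$. Thus $|\tau-\pi|\leq\pi\epsilon'\leq\epsilon$. Extend $\eta$ by the short arc of $c$ from $c(\tau)$ to $c(\pi)$. The extended curve has Euclidean length at most $(1+2\epsilon')\pi v$, and its concatenation with $c|_{[\pi,2\pi]}$ has area operator in $\R Z$. By Proposition~\ref{p local}, the curve $\eta$ stays within distance $\epsilon$ of $c([0,\pi])$ or of $c([\pi,2\pi])$.

In the first case, Proposition~\ref{p rigid} gives $L(\eta)\geq L(c|_{[0,\tau]})=L_0$. In the second case, we apply the same proposition to the curve $\bar\eta$, which ends at $c(2\pi-\tau)$, and to the norm $z\mapsto\|\bar z\|$. It gives $L(\eta)\geq L(c|_{[\tau,2\pi]})=L_0$. Both conclusions contradict $L(\eta)<L_0$. This proves the case $s=4$.

For $s>4$, take the subRiemannian product $G_N\times F_{2,s}$. The inclusion of $G_N$ and the projection onto it are $1$-Lipschitz, so $G_N$ embeds isometrically. \qed

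\subsection{Proof of Corollary~\ref{c groups}}
We use Pansu's theorem \cite{Pansu} in two forms. First, the asymptotic cones of a simply connected nilpotent Lie group with a left-invariant Riemannian metric are subRiemannian Carnot groups of the same step. Second, the asymptotic cones of a lattice in a Carnot group $G$, with a word metric, are isometric to $G$. Here the unit ball of the norm is the convex hull of the projections of the generators to $V_1$.

Let $\Gamma$ be finitely generated and nilpotent of class at most $3$. It acts properly and cocompactly on the Mal'cev completion of its quotient by the torsion subgroup, which we equip with a left-invariant Riemannian metric. By Theorem~\ref{t main}(i), the asymptotic cones of this space contain no isometric circle. So the space is strongly shortcut. By \cite{Hoda}, a group acting properly and cocompactly by isometries on such a space is strongly shortcut.

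For the second claim, take $N$ and $\epsilon'$ as in the previous proof. By Lemma~\ref{l group} and Mal'cev's criterion, $G_N$ has a lattice $\Gamma$, which is finitely generated and nilpotent of class $4$. Its projection to $V$ is a lattice $\Gamma_1$. For large $R$, we can enlarge a given finite generating set of $\Gamma$ to a finite symmetric one that projects onto $\{z\in\Gamma_1:|z|\leq R\}$. For large $R$, the resulting norm, multiplied by $R$, satisfies \eqref{e norm}. So the asymptotic cone of this Cayley graph contains an isometric circle, and after a dilation its length is $1$. \qed

\section{Some examples}\label{s ex}

\subsection{A periodic geodesic in rank four}

\begin{prop}\label{p rank4}
The subRiemannian Carnot group $G_2$ has rank $4$ and step $4$. The lift of $c(t)=(\rho_1e^{it},\rho_2e^{2it})$, parametrized by arc-length, is a periodic geodesic.
\end{prop}

\begin{proof}
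The rank, the step and the periodicity are given by Lemma~\ref{l group}. Let $\epsilon$ be as in Proposition~\ref{p rigid}, and let $\tau v\leq\epsilon$. A shorter competitor for the arc over $[a,a+\tau]$ projects into the $\epsilon$-ball around $c(a)$. By \eqref{e constraints}, it satisfies the integral constraints. After a rotation, this contradicts Proposition~\ref{p rigid}.
\end{proof}

\subsection{Bounded geodesics in free Carnot groups}
Rank $2$ suffices if the step is larger. The idea of making the solution of a polynomial differential equation abnormal by raising the step is due to Hakavuori \cite{Hak}.

\begin{prop}
Let $r\geq2$ and $s\geq7$, and equip $F_{r,s}$ with any scalar product. Then $F_{r,s}$ contains a periodic geodesic. It also contains a bounded non-periodic geodesic defined on all of $\R$.
\end{prop}

\begin{proof}
The orthogonal projection onto a plane of $V_1$ extends to a $1$-Lipschitz retraction onto a copy of $F_{2,s}$. So we can assume $r=2$. Fix a real number $a\geq s$ and $\varphi\notin\pi\Z+a\pi\Z$. Set $\alpha:=at+\varphi$ and $\beta:=t$, and let $\gamma$ be the lift of the Lissajous curve
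\[
(x,y):=(\cos\alpha,\cos\beta).
\]
Its control $u=(-a\sin\alpha,-\sin\beta)$ never vanishes, by the choice of $\varphi$.

Realize $F_{2,s}$ as a closed subgroup of the units of the tensor algebra of $\R^2$ truncated at degree $s$. Then $\dot\gamma=\gamma\otimes u$. Set $\Phi_0:=1$. For $1\leq j\leq s$ we construct an even tensor-valued trigonometric polynomial $\Phi_j(\alpha,\beta)$, of total degree at most $j$, such that
\[
(a\partial_\alpha+\partial_\beta)\Phi_j=\Phi_{j-1}\otimes u .
\]
By induction the right-hand side is odd, so it is a combination of the functions $\sin(m\alpha+m'\beta)$ with $0<|m|+|m'|\leq j$. For these indices $am+m'\neq0$, so we can integrate term by term. With $\Phi:=\sum_{j=0}^s\Phi_j$ we obtain
\[
\gamma(t)=\Phi(\varphi,0)^{-1}\Phi(at+\varphi,t).
\]
Thus $\gamma$ is bounded, and it is periodic if $a$ is rational. If $a$ is irrational, then its projection is dense in a square, so no reparametrization of $\gamma$ is periodic. Both ends of $\gamma$ have infinite length.

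It remains to prove that $\gamma$ is locally minimizing. On $\R^5$, with coordinates $(x,y,w,q,z)$, consider the complete vector fields
\[
X:=\partial_x-\frac ya\partial_w-w\partial_q+q^2\partial_z,\qquad
Y:=\partial_y-ax\partial_w+a(1-x^2)\partial_q .
\]
Give the coordinates the weights $1,1,2,3,7$. Both fields lower the weighted degree, so their brackets of length $8$ vanish. Through the orbit map at $(\cos\varphi,1,0,0,0)$, we view the five coordinates as functions on $F_{2,s}$, and $X,Y$ as its generators.

Differentiation shows that $w=\sin\alpha\sin\beta$ and $q=0$ along $\gamma$. Since $Xz=q^2$ and $Yz=0$, the Lie derivatives of $\df z$ along $X$ and $Y$ vanish on $\gamma$. So $\df z$ is transported by the flow of the control. Along $\gamma$ we have
\[
Xz=Yz=[Y,X]z=0,\qquad[Y,[Y,X]]z=2(Yq)^2=2a^2\sin^4\alpha .
\]
By (F3), the curve is minimizing near every time at which $\sin\alpha\neq0$.

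At the remaining times $\sin\beta\neq0$. There we keep the components in $x,y,w$ and redefine the fields by $Xq=y^2-1$, $Yq=aw$, $Xz=0$ and $Yz=q^2$. Again $q=0$ along $\gamma$. The same argument applies, now with $[X,[X,Y]]z=2\sin^4\beta$.
\end{proof}

\subsection{Strongly convex norms}
For general norms, geodesic loops exist in step $1$: take the boundary of the unit square in the $\ell^1$ plane. Smoothness and strong convexity of the norm do not rescue Theorem~\ref{t main}(i). Without analyticity, a curve can be normal near every time and still have no global co-vector, so that \eqref{e LP} does not apply. Mietton and Rizzi \cite{MR} used a similar non-uniqueness of co-vectors to construct branching geodesics.

\begin{prop}
There is a Carnot group of step $2$ and dimension $8$, with a norm that is strongly convex and smooth away from $0$, which contains a periodic geodesic.
\end{prop}

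\begin{proof}
On $\C^3$ set $\omega_j(x,y):=\langle ix_j,y_j\rangle$. Choose smooth $2\pi$-periodic functions $b_2,b_3:\R\to\C$ with disjoint supports, such that $b_j(t+\pi)=-b_j(t)$ and $\int_0^{2\pi}\langle ib_j,b_j'\rangle\neq0$. Let $Q$ be a smooth, even, $2$-homogeneous function on $\C^3\setminus\{0\}$ such that, near the circle $\{(e^{it},0,0)\}$,
\[
Q(z)=|z_1|\big(\langle b_2(\arg z_1),z_2\rangle+\langle b_3(\arg z_1),z_3\rangle\big).
\]
The flow $\Psi_\epsilon$ of $i\nabla Q$ is odd, $1$-homogeneous, and preserves $\omega_1+\omega_2+\omega_3$. For small $\epsilon$, the function $H:=\frac12|\Psi_\epsilon^{-1}|^2$ has positive definite Hessian away from $0$. So its Legendre transform is $E=\frac12\|\cdot\|^2$ for a smooth strongly convex norm. Since $\Psi_\epsilon$ is symplectic, the loop $p(t):=\Psi_\epsilon(e^{it},0,0)$ satisfies $\dot p=i\nabla H(p)$ and $H(p)=\frac12$.

Near the circle, the flow satisfies $\dot z_j=i|z_1|b_j(\arg z_1)$ for $j=2,3$. Hence $p_j=i\epsilon b_j+O(\epsilon^2)$ in $C^1$, and $p_j$ is supported close to the support of $b_j$. Fix $\epsilon>0$ so small that $p_2$ and $p_3$ have disjoint supports and that the vector $a\in\R^3$ defined by $a_j:=\int_0^{2\pi}\omega_j(p,\dot p)$ has $a_2,a_3\neq0$.

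Let $G$ have Lie algebra $\C^3\oplus(\R^3/\R a)$, with bracket $(\omega_1,\omega_2,\omega_3)$ on $\C^3$. The loop $x:=-ip$ closes in $G$. Let $\gamma$ be a periodic horizontal curve that projects to $x$. Its control $u=\nabla H(p)$ satisfies $\|u\|=1$ and $\nabla E(u)=p$.

Each $m\in\R^3$ orthogonal to $a$ defines a co-vector $\lambda$ that vanishes on $\C^3$, and
\[
\lambda(\Ad_{\gamma(t)}y)=\sum_{j=1}^3m_j\langle p_j(t),y_j\rangle,\qquad\forall y\in\C^3 .
\]
Near any given time, $p_l$ vanishes identically for some $l\in\{2,3\}$. Take $m_j=1$ for $j\neq l$, and choose $m_l$ so that $m$ is orthogonal to $a$. The right-hand side then equals $\langle\nabla E(u(t)),y\rangle$, so $\gamma$ is normal near that time. By (F4), it is a geodesic.
\end{proof}

\end{document}
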